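\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\pt}{\partial_t}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{\Large Non-linear stability\\ of de Sitter flux compactifications}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
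A compact Einstein manifold carrying a flux of top degree can stay at rest while the remaining dimensions expand as de Sitter space. We prove that these Freund--Rubin solutions are non-linearly stable, without symmetry, whenever their scalar Kaluza--Klein masses are positive. Small electrically neutral perturbations (i) are causally geodesically complete, (ii) converge exponentially in the internal directions, and (iii) leave a free metric at infinity in the expanding directions. In particular, cosmic no-hair fails on an open set of data for the Einstein--Maxwell equations in every dimension greater than four. The proof uses the decay of derivatives in the expanding directions to reduce the late-time dynamics to a damped wave system on the internal manifold.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n,q\geq2$. On a Lorentzian manifold of dimension $1+n+q$ we consider Einstein's equations with cosmological constant $\Lambda>0$, coupled to a $q$-form $F$:
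\begin{equation}\label{eq:E}
\Ric_{\mu\nu}=\frac{2\Lambda-(q-1)|F|^2}{n+q-1}\,g_{\mu\nu}+\langle i_\mu F,i_\nu F\rangle,\qquad dF=0,\qquad \delta F=0 .
\end{equation}
Here $|F|^2=\frac1{q!}F_{\mu_1\dots\mu_q}F^{\mu_1\dots\mu_q}$ and $\delta=-\nabla^\mu i_\mu$. For $q=2$ these are the Einstein--Maxwell equations.

Besides de Sitter space, \eqref{eq:E} has solutions in which only $n$ spatial dimensions expand. Let $(M,\gamma)$ be a closed, connected, oriented $q$-manifold with $\Ric(\gamma)=\kappa\gamma$ and volume form $\Omega$. For a constant $f>0$, the pair
\begin{equation}\label{eq:FR}
\bar g=-dt^2+\cosh^2\!t\;g_{\Sp^n}+\gamma,\qquad \bar F=f\,\Omega
\end{equation}
solves \eqref{eq:E} on $\R\times\Sp^n\times M$ exactly when
\begin{equation}\label{eq:par}
\kappa=n+f^2,\qquad 2\Lambda=n(n+q-1)+(q-1)f^2 .
\end{equation}
We have set the Hubble constant $H$ to $1$ using the scaling $(g,F,\Lambda)\mapsto(H^2g,H^{q-1}F,H^{-2}\Lambda)$. These are the de Sitter members of the Freund--Rubin family \cite{FR,RSS,BDM}. For $n=3$ they are the basic model of an accelerating universe whose extra dimensions are held fixed by a flux.

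Penrose has argued that curved extra dimensions are prone to collapse under small perturbations \cite{Pen}. The linear perturbations of \eqref{eq:FR} were determined in \cite{BDM,HLZ,BD}, and in a certain range of parameters none of them grow. This leaves the following question.
\begin{quote}\itshape
In that range, do small perturbations of \eqref{eq:FR} remain free of singularities under the non-linear evolution? Does the internal manifold return to its equilibrium size and shape?
\end{quote}
We show that both answers are yes.

\subsection{Basic difficulties}

In de Sitter space the expansion suppresses every spatial derivative, and at late times the field equations become ordinary differential equations. In \eqref{eq:FR} the internal manifold never leaves the horizon of an observer. Waves travel around it forever, the Weyl curvature does not decay, and the limiting equations are a quasilinear wave system on $\R\times M$.

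The coupling between metric and flux in that system has size $f$, which can be arbitrarily large compared to the rate of expansion. It cannot be absorbed as an error. The usual wave gauge also has exponentially growing modes.

Finally, the perturbed metric does not converge to \eqref{eq:FR}. The geometry of the expanding factor freezes at a value that depends on the point and is not known in advance.

\subsection{Assumptions on the internal manifold}

Let $\Delta$ be the Lichnerowicz Laplacian of $\gamma$, equal to $d\delta+\delta d$ on forms, and put
\[
\beta=\frac{nf^2}{n+q-1},\qquad \lambda_*=\frac{q\kappa}{q-1}.
\]
Non-zero eigenvalues on functions are at least $\lambda_*$, with equality only on the round sphere. We assume:
\begin{itemize}
\item[(S1)] $q\beta>\kappa$.
\item[(S2)] Every eigenvalue $\lambda>\lambda_*$ of $\Delta$ on functions satisfies $\lambda>2\kappa+2(q-2)\beta$.
\item[(S3)] Every eigenvalue $\lambda$ of $\Delta$ on transverse traceless symmetric $2$-tensors satisfies $\lambda>2\kappa$.
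\end{itemize}
These are the known conditions for all scalar Kaluza--Klein fields to have positive squared mass \cite{BDM,HLZ,BD}.

\subsection{Main result}

Initial data $(g_0,k_0,F_0,E)$ consist of the first and second fundamental forms and the pull-backs of $F$ and of its contraction with the unit normal. They satisfy the Einstein constraints, $dF_0=0$ and $\delta_{g_0}E=0$. Two quantities are conserved.

The \emph{electric charge} is the class in $H^{n+1}(M;\R)$ of the pull-back of $*F$ to $M$. It must vanish if $F$ is to converge to a multiple of $\Omega$. It vanishes automatically when $H^{n+1}(M;\R)=0$, for instance when $q\leq n$.

The \emph{magnetic flux} is $\int_MF=f'\int_M\Omega$. The product of de Sitter space of Hubble constant $H$ with $(M,\gamma'=e^{2\psi}\gamma)$, together with $F=f'\Omega$, solves \eqref{eq:E} with the same $\Lambda$ if
\begin{equation}\label{eq:family}
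\kappa e^{-2\psi}=\kappa-\beta+\beta(f'/f)^2e^{-2q\psi},\qquad nH^2=\kappa e^{-2\psi}-f'^2e^{-2q\psi}.
\end{equation}
By (S1) and the implicit function theorem, each $f'$ near $f$ determines $(H,\gamma')$ near $(1,\gamma)$.

\begin{theorem}
Assume (S1)--(S3), and let $l\geq2$. There are $\theta>0$, an integer $N$, and a neighbourhood $\mathcal U$ in $H^{N+1}\times H^N\times H^N\times H^N$ of the data induced by \eqref{eq:FR} on $\{t=0\}$, such that the following holds for all smooth initial data in $\mathcal U$ with zero electric charge.
\begin{itemize}
\item[(i)] The maximal globally hyperbolic development is future and past causally geodesically complete.
\item[(ii)] The future of a suitable Cauchy hypersurface can be identified with $[T,\infty)\times\Sp^n\times M$ so that
\[
g=H^{-2}\bigl(-dt^2+e^{2t}\sigma_+\bigr)+\gamma'+O(e^{-\theta t}),\qquad F=f'\Omega+O(e^{-\theta t}).
\]
Here $\sigma_+$ is a $C^l$ Riemannian metric on $\Sp^n$, and $(H,\gamma')$ is determined by the magnetic flux. The corresponding statement holds towards the past.
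\end{itemize}
The errors are measured, with $l$ derivatives and uniformly on $\Sp^n\times M$, in orthonormal frames of $-dt^2+e^{2t}g_{\Sp^n}+\gamma$. They, and $\sigma_+-\frac14g_{\Sp^n}$, can be made arbitrarily small by shrinking $\mathcal U$.
\end{theorem}

\begin{remark}
For data posed at a late time, $\Sp^n$ may be replaced by any closed, connected, oriented Riemannian $n$-manifold; see Proposition~\ref{prop:late}. The set $\mathcal U$ contains an infinite-dimensional family of solutions of the constraints; see Appendix~\ref{app:data}.
\end{remark}

The cosmic no-hair conjecture asserts that generic future complete solutions with $\Lambda>0$ look like de Sitter space to late observers \cite{Wald,AR}. Product spacetimes such as Nariai's are the reason for the word ``generic'', and in four dimensions they are expected to be unstable. Taking $M=\Sp^2$ in the Theorem shows that the situation in higher dimensions is different.

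\begin{corollary}\label{cor:hair}
In every spacetime dimension at least five, the Einstein--Maxwell equations with $\Lambda>0$ have a non-empty open set of initial data on a closed manifold with the following properties. The developments are causally geodesically complete, and $|F|^2$ and the Weyl curvature have non-zero limits along every future inextendible causal curve.
\end{corollary}

This says nothing about the conjecture in four dimensions, where it is stated in \cite{AR}.

\subsection{Comments on the proof}

Our top-order estimate resembles the global redshift effect of Schlue \cite{Sch}. He observed that expansion alone gives a sign to the bulk term of an energy current, and that a suitably weighted commutator preserves this sign. No knowledge of the limiting geometry is needed. In \cite{Sch} all directions expand, and the conclusion is decay of the Weyl curvature. That conclusion is false here, and we work with a wave system for the metric and the potential instead of the Bel--Robinson tensor.

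Each commutation with a unit derivative in an expanding direction increases the damping rate by one. A commutation along $M$ leaves it unchanged. We obtain
\begin{equation}\label{eq:introred}
\bigl\|(\text{unit expanding derivative})^j(\text{internal derivative})^{N-j}U\bigr\|\lesssim e^{(A-j)t},
\end{equation}
where $U$ is the perturbation and \emph{$A$ is independent of $N$} (Section~\ref{sec:red}).

Because of the gain in the expanding directions, the fibres $\{x\}\times M$ decouple at late times. On each fibre the expansion survives as the friction term in
\[
\cD=\pt^2+n\pt .
\]
In Section~\ref{sec:eq} we choose a gauge in which this friction damps every mode, apart from the frozen metric and the electric charge. In Section~\ref{sec:lin} we verify this and deduce exponential decay on a fibre, with a fixed loss of derivatives. Since $A$ does not depend on $N$, interpolation with \eqref{eq:introred} recovers the lost derivatives (Section~\ref{sec:boot}).

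\subsection{Further comments on the assumptions}

On the round sphere (S3) always holds, and (S1), (S2) reduce to
\[
\tfrac12(q-1)(q-2)\beta<\kappa<q\beta .
\]
This range is non-empty for $q=2,3,4$, as found in \cite{BDM}.

For $q=2,3$ the manifold $M$ is a spherical space form, and (S2), (S3) are automatic because $\beta<\kappa$. We show in Appendix~\ref{app:inst} that the conclusion of the Theorem is false when (S1) fails, even marginally. Thus for $q=2,3$ the stability problem is completely solved: \emph{the solution is non-linearly stable if and only if $n(q-1)f^2>2\Lambda$.}

For $q\geq4$, a strict violation of (S2) or (S3) produces a growing linear mode. We do not prove non-linear instability in that case, and we do not treat equality in (S2) or (S3).

\subsection{Relation to earlier work}

The closest results are the linear ones: Bousso, DeWolfe and Myers \cite{BDM} for spheres, and Hinterbichler, Levin and Zukowski \cite{HLZ} and Brown and Dahlen \cite{BD} for more general $M$. The physical mass matrices in Section~\ref{sec:lin} are theirs. We derive them again because we need all modes of a gauge-fixed system. Corman, East and Johnson \cite{CEJ} studied the non-linear evolution numerically, for solutions depending on time and one internal angle. We know of no earlier non-linear stability theorem for a de Sitter compactification.

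When all directions expand, stability goes back to Friedrich \cite{Fri} and Ringstr\"om \cite{Rin08}; see \cite{Lei} for recent work in all dimensions. The problem behind \cite{Sch} was solved in \cite{FS,HV24}. For $\Lambda=0$, stability of compactifications was proved in \cite{Wy,BFK} for perturbations independent of an internal torus, in \cite{ABWY} for special holonomy and many large dimensions, and in \cite{HSW} for $\R^{1+3}\times\Sp^1$. In those settings there is no restoring force on the internal volume.

Several tools are borrowed. Damped wave gauges are used in \cite{GCHM,Rin08}. We follow Hintz and Vasy \cite{HV18} in treating constraint-violating, physical and gauge modes in succession. The term $\eta$ in our gauge imitates the 't~Hooft gauge of Higgs theory. Interpolation between a decaying low norm and a growing high norm is used in \cite{FRS,Fang}.

\section{Einstein's equations with cosmological constant and flux}\label{sec:eq}

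Let $(\Sigma,\sigma)$ be a closed, connected, oriented Riemannian $n$-manifold, and $X=\Sigma\times M$. We work on $[T,\infty)\times X$, $T\geq0$, and write
\[
g=\hat g+h,\qquad \hat g=-dt^2+e^{2t}\sigma+\gamma,\qquad F=f\Omega+F_1+da .
\]
Here $a$ is a $(q-1)$-form, and $F_1$ is a fixed harmonic $q$-form on $(X,\sigma+\gamma)$ with $\|F_1\|_{L^2}\leq1$, each of whose terms has at least one leg along $\Sigma$. By the Hodge and K\"unneth theorems, every closed $q$-form on $X$ near $f\Omega$ with the same magnetic flux can be written in this way.

\subsection{Damped wave gauge}

Let $\mathring\nabla$ be the connection of $-dt^2+\sigma+\gamma$, and $\tau^\lambda=g^{\mu\nu}(\mathring\Gamma^\lambda_{\mu\nu}-\Gamma^\lambda_{\mu\nu})$. Let $\pi_\Sigma$ be the projection to $T\Sigma$ given by the product structure. Define a vectorfield $\eta$ tangent to $M$ by $a|_M=f\,i_\eta\Omega$. We set
\begin{align}
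V&=\tau+n\pt+\pi_\Sigma(\operatorname{grad}_gt)+2\kappa\eta,\label{eq:V}\\
Z&=-g^{\mu\nu}i_\mu\mathring\nabla_\nu a+n\,i_{\pt}a,\qquad Y=dZ+dt\wedge Z .\label{eq:Y}
\end{align}
We identify $V$ with a $1$-form using $g$, and put
\begin{align*}
\mathcal C(V)&=2\kappa\bigl(dt\otimes V+V\otimes dt-V(\pt)\,dt\otimes dt\bigr),\\
\mathbf G&=\Ric-\tfrac12Rg+\Lambda g-\langle i_\cdot F,i_\cdot F\rangle+\tfrac12|F|^2g .
\end{align*}
The first equation in \eqref{eq:E} is equivalent to $\mathbf G=0$. The \emph{reduced system} is
\begin{equation}\label{eq:red}
2\mathbf G+\mathcal L_Vg-(\dv V)g+\mathcal C(V)=0,\qquad \delta F+Y=0 .
\end{equation}
After reversing the trace in the first equation, the principal parts are $-g^{\mu\nu}\mathring\nabla_\mu\mathring\nabla_\nu g$ and $-g^{\mu\nu}\mathring\nabla_\mu\mathring\nabla_\nu a$. So \eqref{eq:red} is a system of quasilinear wave equations. The standard theorems on local existence, continuation and Cauchy stability apply; see \cite{Rin09}.

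Given initial data with $F_0=f\Omega+F_1+da_0$, write $a=dt\wedge b+c$, where $b$ and $c$ contain no $dt$. At $t=T$ prescribe
\begin{equation}\label{eq:data}
g=-dt^2+g_0,\quad \pt g|_{TX}=2k_0,\quad b=0,\quad c=a_0,\quad \pt c=E .
\end{equation}
The remaining derivatives $\pt g_{0\mu}$ and $\pt b$ are uniquely determined by requiring $V=0$ and $Z|_{TX}=0$ at $t=T$.

\begin{lemma}\label{lem:prop}
The solution of \eqref{eq:red} with these data solves \eqref{eq:E}.
\end{lemma}

\begin{proof}
Every solution of \eqref{eq:red} satisfies
\begin{equation}\label{eq:Yprop}
\delta Y=0,\qquad dY+dt\wedge Y=0 .
\end{equation}
Initially the tangential part of $Y$ vanishes because $Z|_{TX}=0$, and the normal part because $\delta_{g_0}E=0$. By \eqref{eq:Yprop}, $\pt Y=0$ initially as well, and $(d\delta+\delta d)Y=-\delta(dt\wedge Y)$. Hence $Y=0$.

Now $\dv\mathbf G$ is a contraction of $F$ with $\delta F=-Y$, so the divergence of the first equation in \eqref{eq:red} reads
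\begin{equation}\label{eq:Vprop}
\Box V+\Ric(V)+\dv\mathcal C(V)=0 .
\end{equation}
Initially $V=0$, and the Einstein constraints together with \eqref{eq:red} give $\nabla V=0$. Hence $V=0$.
\end{proof}

\subsection{Rescaled components}

We \emph{rescale} a tensor by multiplying each covariant $\Sigma$-slot by $e^{-t}$ and each contravariant one by $e^t$. This turns $\hat g$ into $-dt^2+\sigma+\gamma$. Let $u$ be the rescaled pair $(h,a)$. Let $D=(D^\Sigma,D^M)$ be the connection of $\sigma+\gamma$. All norms on $X$ refer to this fixed metric. Put
\[
\partial=(\pt,\,e^{-t}D^\Sigma,\,D^M),\qquad \uu=(u,\pt u),\qquad U=(u,\partial u).
\]

Under rescaling, $\mathring\nabla$ becomes $\partial$ plus a constant algebraic operator. The tensors $dt,\pt,\pi_\Sigma,\Omega$ and the curvature of $\gamma$ are unchanged. The curvature of $\sigma$, $F_1$ and $\mathring\nabla F_1$ acquire at least one factor $e^{-t}$. Therefore \eqref{eq:red} takes the form
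\begin{equation}\label{eq:wave}
g^{\mu\nu}\partial_\mu\partial_\nu u=\mathcal B(U)+e^{-t}\mathcal B_1(e^{-t},U),
\end{equation}
where $g^{\mu\nu}$ is also rescaled. The bundle maps $\mathcal B,\mathcal B_1$ are smooth for small $U$ and $e^{-t}\in[0,1]$, and $\mathcal B$ is the same as for flat $\sigma$ and $F_1=0$.

Since $V=0$ and $Z=0$ for $(g,a)=(\hat g,0)$, small data \eqref{eq:data} satisfy, in rescaled components and for large $N$,
\begin{equation}\label{eq:size}
\|U(T)\|_{H^N}\lesssim\|(g_0-e^{2T}\sigma-\gamma,\;a_0)\|_{H^{N+1}}+\|(k_0-e^{2T}\sigma,\;E)\|_{H^N}.
\end{equation}

\subsection{Fibre system}\label{sec:fibre}

Solve \eqref{eq:wave} for $\pt^2u$, and collect $\mathcal B_1$ and all terms containing $D^\Sigma$. This gives
\begin{equation}\label{eq:fibre}
\pt\uu=\mathcal F(\uu)+e^{-t}\mathcal R .
\end{equation}
Here $\mathcal F$ is an autonomous second order operator which differentiates only along $M$, and $\mathcal R$ is a smooth function of $e^{-t},\uu,D\uu,D^2\uu$ and the point.

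Fix $x\in\Sigma$ and identify $T_x\Sigma$ with Euclidean $\R^n$. Then $\pt\uu=\mathcal F(\uu)$ is precisely \eqref{eq:red} on $\R\times\R^n\times M$, with $F_1=0$, for fields invariant under translations of $\R^n$. This system is $GL(n)$-invariant, because \eqref{eq:V}--\eqref{eq:red} use the connection of $\sigma$ but not $\sigma$ itself.

For a small symmetric form $z$ on $\R^n$, let $\uu_z$ denote the state with $u=(z,0)$ and $\pt u=0$. It represents the solution
\[
g=-dt^2+e^{2t}(\sigma_x+z)+\gamma,\qquad F=f\Omega,
\]
which has $V=0$ and $Y=0$. Thus $\mathcal F(\uu_z)=0$. The linearisation $\cA_z=\mathcal F'(\uu_z)$ is conjugate to $\cA_0$ by the action of $(1+z)^{1/2}\in GL(n)$.

Let $\cK$ be the finite-dimensional space spanned by the $\uu_z$ and by the stationary states
\begin{equation}\label{eq:charged}
h=0,\qquad a=e^{nt}\,\omega\wedge dx^1\wedge\dots\wedge dx^n ,
\end{equation}
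where $\omega$ is a harmonic $(q-n-1)$-form on $M$, if there are any. The space $\cK$ is $GL(n)$-invariant.

\section{Freund--Rubin cosmology}\label{sec:lin}

In this section we linearise at $g=-dt^2+e^{2t}|dx|^2+\gamma$, $F=f\Omega$, and all perturbations are independent of $x$. We keep the letters $h,a,V,Y$ for the linearised quantities. Formulas are in unrescaled components unless stated otherwise.

\begin{proposition}\label{prop:lin}
Assume (S1)--(S3). There are $\theta\in(0,\frac13]$, $m_0$ and $C$ such that, for all small $z$, we have $\cA_z\cK=0$ and
\[
\dist_{L^2(M)}\bigl(e^{t\cA_z}w,\cK\bigr)\leq Ce^{-2\theta t}\|w\|_{H^{2m_0}(M)},\qquad t\geq0 .
\]
The constants are locally uniform in $f$, when $\gamma$ is scaled according to \eqref{eq:par}.
\end{proposition}

By conjugation it suffices to treat $z=0$.

\subsection{General properties}

We identify vectors and $1$-forms on $M$, and write $\cS\omega=\frac12\mathcal L_\omega\gamma$. The following facts are classical \cite{Lich,Besse}. Since $\gamma$ is Einstein, $\Delta$ commutes with
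\begin{equation}\label{eq:ops}
d_M,\quad\delta_M,\quad *_M,\quad\cS,\quad\dv,\quad\tr,\quad\phi\mapsto\phi\gamma ,
\end{equation}
and
\begin{equation}\label{eq:divS}
2\dv\cS\omega=(2\kappa-\Delta-d_M\delta_M)\omega,\qquad\tr\cS\omega=-\delta_M\omega .
\end{equation}
There are no harmonic $1$-forms. A co-closed $1$-form with eigenvalue $\lambda$ has $\lambda\geq2\kappa$, with equality exactly for Killing fields. A non-constant eigenfunction has $\lambda\geq\lambda_*>n$, and its Hessian is pure trace exactly when $\lambda=\lambda_*$. Every symmetric $2$-tensor is the sum of a transverse traceless tensor and a tensor $\cS\omega+\phi\gamma$.

The linearised Ricci tensor is
\begin{equation}\label{eq:linric}
\tfrac12\bigl(\Delta_Lh_{\mu\nu}+\nabla_\mu(\dv h)_\nu+\nabla_\nu(\dv h)_\mu-\nabla_\mu\nabla_\nu\tr h\bigr),
\end{equation}
where $\Delta_L$ is the sum of the Lichnerowicz operators of de Sitter space and $M$. The other linearised terms in \eqref{eq:red} involve $M$ only through \eqref{eq:ops}. So the entries of $\cA_0$ are linear combinations of products of $\Delta$ and the operators \eqref{eq:ops}. In particular $\cA_0$ preserves the complexified eigenspaces $E_\lambda$ of $\Delta$. By elliptic regularity its $L^2$ norm on $E_\lambda$ is at most $C(1+\lambda)$.

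\begin{lemma}\label{lem:block}
There is $m_0=m_0(n,q)$ such that each $w\in E_\lambda$ lies in an $\cA_0$-invariant subspace of dimension at most $m_0$.
\end{lemma}

\begin{proof}
The components of $w$ are a fixed number of forms on $M$ and two symmetric tensors $h_1,h_2$. For each of these forms $\omega$, and for $\omega=\dv h_i$ and $\omega=\tr h_i$, take $\omega,d_M\omega,\delta_M\omega,d_M\delta_M\omega$ and their Hodge duals. Their span $\mathcal P=\bigoplus\mathcal P^j$ is invariant under $d_M,\delta_M,*_M$, because $\Delta=\lambda$. Consider the states whose form components lie in $\mathcal P$ and whose tensor components lie in the span of $h_1,h_2,\mathcal P^0\gamma,\cS\mathcal P^1$. By \eqref{eq:divS} they form an invariant subspace.
\end{proof}

Call a polynomial $s^2+b_1s+b_0$, or the corresponding operator in $\pt$, \emph{damped} if $b_1,b_0>0$. Its roots then have real part at most $-\min(b_1/2,b_0/b_1)$. Below we meet finitely many families of damped polynomials, indexed by eigenvalues $\lambda$. In each family $b_1$ is independent of $\lambda$ and $b_0=\lambda+O(1+\sqrt\lambda)$. As the spectrum is discrete, we can fix $\theta\in(0,\frac13]$, locally uniformly in $f$, so that all their roots have real part at most $-3\theta$.

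A \emph{mode} is a solution of $\pt w=\cA_0w$ equal to $e^{st}$ times a polynomial in $t$ with values in one $E_\lambda$, where $\operatorname{Re}s>-3\theta$. A quantity with this time dependence vanishes if it is annihilated by a damped operator, or by $\pt+b_1$ with $b_1\geq1$. It is independent of $t$ if it is annihilated by $\cD$. We will show that
\begin{equation}\label{eq:goal}
\text{every mode is a constant element of }\cK .
\end{equation}

By $O(n)$-invariance the equations decouple into the following types, where $j$ is the number of factors $dx^i$ in $a$:
\begin{itemize}
\item \emph{scalar:} the components of $h$ along $\cN=\R_t\times M$, the trace of $h_{ii'}$, and $a$ with $j=0$;
\item \emph{vector:} the mixed components of $h$ between $\R^n$ and $\cN$, and $a$ with $j=1$;
\item \emph{tensor:} the trace-free part of $h_{ii'}$;
\item \emph{form:} $a$ with a fixed $j\geq2$.
\end{itemize}
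An unrescaled component with $j$ lower $\R^n$-indices has exponent $s+j$. For a form with $j$ factors $dx^i$, written last,
\begin{equation}\label{eq:ddelta}
\begin{aligned}
d(dt\wedge b+c)&=dt\wedge(\pt c-d_Mb)+d_Mc,\\
\delta(dt\wedge b+c)&=(\pt+n-2j)b+\delta_Mc-dt\wedge\delta_Mb .
\end{aligned}
\end{equation}
On $\cN$ the same formulas hold with $n-2j$ replaced by $0$. For $a=dt\wedge b+c$, \eqref{eq:Y} becomes
\begin{equation}\label{eq:Ylin}
Y=d_MZ'+dt\wedge\bigl((\pt+1)Z'+d_M\delta_Mb\bigr),\qquad Z'=(\pt+n)b+\delta_Mc .
\end{equation}

\subsection{Gauge conditions}

\begin{lemma}\label{lem:con}
A scalar or vector mode has $Y=0$ and $V=0$. It therefore solves the linearisation of \eqref{eq:E}.
\end{lemma}

\begin{proof}
The linearisation of \eqref{eq:Yprop}, with \eqref{eq:ddelta}, gives $[(\pt+1)(\pt+n-2j)+\lambda]Y=0$. The polynomial $(s+j+1)(s+n-j)+\lambda$ is damped for $j=0,1$, since $n\geq2$. So $Y=0$, and the linearisation of \eqref{eq:Vprop} holds.

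Write $V=V_0\,dt+V_i\,dx^i+V_M$. Then $\dv\mathcal C(V)=2\kappa\bigl((\dv V_M)dt-(\pt+n)V\bigr)$, with $\pt$ acting on components. Using $\Box+\Ric=2\Ric-(d\delta+\delta d)$ and \eqref{eq:ddelta}, we find
\begin{align*}
[(\pt+n)(\pt+2\kappa)+\lambda-2\kappa]V_M&=0,\\
[(\pt+n)(\pt+2\kappa)+\lambda-2n]V_0&=2\kappa\dv V_M,\\
[(\pt+n)(\pt+2\kappa-2)+\lambda]V_i&=0 .
\end{align*}
The first two operators are damped because $\kappa>n\geq2$. The third gives the damped polynomial $(s+n+1)(s+2\kappa-1)+\lambda$. Hence $V=0$.
\end{proof}

\subsection{Tensor and form modes}

For a tensor mode the rescaled components satisfy $(\cD+\lambda)h_{ii'}=0$. So it vanishes unless $\lambda=0$, in which case it is a constant $\uu_z$.

\begin{lemma}\label{lem:form}
The modes with $h=0$ and $j\geq1$ are exactly the states \eqref{eq:charged}.
\end{lemma}

\begin{proof}
By \eqref{eq:ddelta} and \eqref{eq:Ylin}, the equation $\delta da+Y=0$ is
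\[
L_1c+2j\,d_Mb=0,\qquad L_2b+\delta_Mc=0,
\]
with $L_1=\pt(\pt+n-2j)+\lambda$ and $L_2=(\pt+1)(\pt+n)+\lambda$. Eliminating $c$ gives $(L_1L_2-2j\lambda)d_Mb=0$. With $\pt=s+j$ this operator factors as
\[
\bigl[(s+j)(s+n+j)+\lambda\bigr]\bigl[(s+j+1)(s+n-j)+\lambda\bigr].
\]
Both factors are damped if $\lambda>0$, so $d_Mb=0$. This is also true if $\lambda=0$. Thus $L_1c=0$.

The polynomial of $L_1$ is $s^2+ns+j(n-j)+\lambda$. It is damped unless $j=n$ and $\lambda=0$, and in that case $c$ is as in \eqref{eq:charged}. In either case $\delta_Mc=0$, so $L_2b=0$ and $b=0$. Conversely, \eqref{eq:charged} solves the equations.
\end{proof}

\subsection{Vector modes}

\begin{lemma}\label{lem:vec}
Every vector mode vanishes.
\end{lemma}

\begin{proof}
The coordinate directions decouple. For one coordinate $x$, write
\[
h=e^{2t}(dx\otimes B+B\otimes dx),\qquad da=dx\wedge P,
\]
where $B=B_0\,dt+B'$ and $P=dt\wedge P_0+i_p\Omega$ are forms on $\cN$. From $dP=0$ we get $\dv p=0$ and $d_MP_0=i_{\pt p}\Omega$.

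Use $2\Ric(\partial_x,\cdot)=\delta d(\partial_x)^\flat$ for the Killing field $\partial_x$, and $\operatorname{grad}x=e^{-2t}\partial_x-B^\sharp$ to first order. By Lemma~\ref{lem:con}, the mixed Einstein equation, the $x$-component of $\delta F=0$, and $V^x=e^{-t}\dv(e^t\operatorname{grad}x)=0$ then give
\begin{gather}
\delta_\cN\bigl(e^{(n+2)t}dB\bigr)=2fe^{nt}p,\qquad \delta_\cN\bigl(e^{(n-2)t}P-fe^{nt}i_{B'}\Omega\bigr)=0,\label{eq:vec}\\
(\pt+n+1)B_0+\delta_MB'=0 .\label{eq:vecgauge}
\end{gather}
Let $B^c$ be the co-closed part of $B'$. Restrict \eqref{eq:vec} to $M$. Take the co-closed part of the first equation, and apply $d_M$ to the second. The result is
\[
\left[\cD+n-1+\begin{pmatrix}\lambda-2n&-2f\\-f\lambda&\lambda\end{pmatrix}\right]\begin{pmatrix}e^tB^c\\e^{-t}p\end{pmatrix}=0 .
\]
Only $\lambda\geq2\kappa$ occurs here. The matrix has distinct real eigenvalues $\lambda-n\pm(n^2+2f^2\lambda)^{1/2}$. They are non-negative, because their product is $\lambda(\lambda-2\kappa)$ by \eqref{eq:par}. As $n-1>0$, the diagonalised operators are damped. So $B^c=p=0$, and $B'$ is exact.

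The $dt$-component of the first equation in \eqref{eq:vec} says that the exact form $\pt B'-d_MB_0$ is co-closed, hence zero. With \eqref{eq:vecgauge} this yields $[\pt(\pt+n+1)+\lambda]B=0$. The exponent of $B$ is $s-1$, so the polynomial is $s^2+(n-1)s+\lambda-n$. It is damped for every non-zero eigenvalue on functions. If $\lambda=0$, then $B'=0$ and \eqref{eq:vecgauge} reads $(\pt+n)(e^tB_0)=0$. Thus $h=0$ in all cases, and Lemma~\ref{lem:form} with $j=1<n$ gives $a=0$.
\end{proof}

\subsection{Scalar modes}

\begin{lemma}\label{lem:scal}
For every scalar mode there is a vectorfield $\xi=\xi^0\pt+\xi'$ on $\cN$, with the same $\lambda$ and the same type of time dependence, such that $h=\mathcal L_\xi g$ and $da=f\,d\,i_{\xi'}\Omega$.
\end{lemma}

\begin{proof}
We use only the linearisation of \eqref{eq:E}, so we may subtract pairs $(\mathcal L_\xi g,f\,i_{\xi'}\Omega)$. By \eqref{eq:linric}, the transverse traceless part of $h|_M$ is annihilated by $\cD+\lambda-2\kappa$. It vanishes by (S3). We choose $\xi'$ to make $h|_M$ pure trace, and then $\xi^0$ to remove the exact part of $h(\pt,\cdot)|_M$. To first order the perturbed fields are now
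\begin{gather*}
-(1+2\Phi)dt^2+2\zeta\,dt+e^{2t}(1+2\Psi)|dx|^2+(1+2\psi)\gamma,\\
F=f(1+\rho)\Omega+f\,dt\wedge i_v\Omega,
\end{gather*}
where $\dv\zeta=0$, $\rho=\dv\eta$ and $\pt\rho=\dv v$.

Up to sign, the Hodge dual of $F$ on $\cN$ is
\[
J=f\bigl[(1+\rho+\Phi-q\psi)dt+v-\zeta\bigr].
\]
The field equations state that $e^{n(t+\Psi)}J$ is closed and that, along $\cN$,
\[
\Ric=\bigl(\kappa+2\beta(\rho-q\psi)\bigr)g+J\otimes J .
\]
In \eqref{eq:linric} we have $\tr h=2(\Phi+n\Psi+q\psi)$ and
\[
\dv h=2(\pt\Phi+n\Phi-n\Psi)dt+2d_M\psi-(\pt+n)\zeta ,
\]
and $\Delta_L$ acts as $\cD+\lambda$ on the $MM$- and $tM$-components. With $\Theta=\Phi+n\Psi+(q-2)\psi$ we obtain
\begin{gather}
d_M(v-\zeta)=0,\qquad(\pt+n)(v-\zeta)=d_M\bigl(\rho+\Theta-2(q-1)\psi\bigr),\label{eq:s1}\\
d_M\bigl[n(\Phi-\Psi-\pt\Psi)-(q-1)\pt\psi\bigr]+\tfrac12(\lambda-2\kappa)\zeta=f^2(v-\zeta),\label{eq:s2}\\
\bigl[(\cD+\lambda-2\kappa)\psi-2\beta(\rho-q\psi)\bigr]\gamma=\cS d_M\Theta+(\pt+n)\cS\zeta .\label{eq:s3}
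\end{gather}
By \eqref{eq:s1}, $v-\zeta$ is exact. The co-closed part of \eqref{eq:s2} then shows that $\zeta$ is Killing, and we remove it by a Killing field $\xi'$ with $\pt\xi'=\zeta$. Now $v$ is exact, and the divergence of \eqref{eq:s1} is
\begin{equation}\label{eq:s4}
(\cD+\lambda)\rho=\lambda\bigl(2(q-1)\psi-\Theta\bigr).
\end{equation}
If $\lambda$ is not an eigenvalue on functions, nothing is left. Otherwise there are three cases.

\emph{Case $\lambda>\lambda_*$.} The trace-free part of \eqref{eq:s3} gives $\Theta=0$, and hence
\[
\left[\cD+\begin{pmatrix}\lambda+2q\beta-2\kappa&-2\beta\\-2(q-1)\lambda&\lambda\end{pmatrix}\right]\begin{pmatrix}\psi\\\rho\end{pmatrix}=0 .
\]
The matrix has distinct real eigenvalues and positive trace. Its determinant $\lambda(\lambda-2\kappa-2(q-2)\beta)$ is positive by (S2). So $\psi=\rho=0$.

\emph{Case $\lambda=\lambda_*$.} For $\chi$ in this eigenspace, $\xi=(\pt\chi)\pt+d_M\chi$ preserves the form of the metric and changes $\psi$ by $-\lambda\chi/q$. We use it to arrange $\psi=0$. Then \eqref{eq:s3} gives $\lambda\Theta=2q\beta\rho$, and \eqref{eq:s4} gives $(\cD+\lambda+2q\beta)\rho=0$. So $\rho=\Theta=0$.

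In both cases $v=0$ and $\Phi=-n\Psi$. Then \eqref{eq:s2} becomes $(\pt+n+1)\Psi=0$, so $\Psi=\Phi=0$.

\emph{Case $\lambda=0$.} Here $\rho=0$ and $v=0$. By \eqref{eq:s3}, $(\cD+2q\beta-2\kappa)\psi=0$, so $\psi=0$ by (S1). We remove $\Psi$ by a choice of $\xi^0(t)$. The Hamiltonian constraint $n(n-1)(1-2\Phi)+q\kappa=2\Lambda+f^2$ then gives $\Phi=0$.
\end{proof}

\begin{lemma}\label{lem:gauge}
Every scalar mode is a constant $\uu_z$.
\end{lemma}

\begin{proof}
Take $\xi$ from Lemma~\ref{lem:scal}, write $a=dt\wedge b+f\,i_\eta\Omega$, and put $\eta_1=\eta-\xi'$. The identity $da=f\,d\,i_{\xi'}\Omega$ says that $\dv\eta_1=0$ and $d_Mb=f\,i_{\pt\eta_1}\Omega$.

For $h=\mathcal L_\xi g$, the variation of $\tau^0=\Box_gt$ is $-\Box\xi^0$, and that of the $M$-component of $\tau$ is $-(\Box+\kappa)\xi'$. So $V=0$ reads
\[
(\cD+\lambda)\xi^0=0,\qquad(\cD+\lambda)\xi'+2\kappa\eta_1=0 .
\]
Hence $\xi^0$ is a constant and the exact part of $\xi'$ vanishes. By \eqref{eq:Ylin}, the equation $d_MZ'=0$ becomes
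\[
(\cD+\lambda)\eta_1+\lambda\xi'=0 .
\]
The system for the co-closed pair $(\xi',\eta_1)$ diagonalises to $\cD+\lambda\pm\sqrt{2\kappa\lambda}$. If $\lambda>2\kappa$, both fields vanish. If $\lambda=2\kappa$, then $(\cD+4\kappa)\eta=0$, so $\eta=0$ and $\cD\xi'=0$.

In all cases $\eta=0$ and $\xi'$ is a time-independent Killing field. Thus $h=2\xi^0e^{2t}|dx|^2$ and $d_Mb=0$. Finally, the $dt$-component of $Y=0$ is $[(\pt+1)(\pt+n)+\lambda]b=0$, so $b=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}

We have proved \eqref{eq:goal}. Moreover $\cA_0\cK=0$, by Lemma~\ref{lem:form} and because $\mathcal F(\uu_z)=0$. So the operator induced by $\cA_0$ on $E_\lambda/(E_\lambda\cap\cK)$ has its spectrum in $\operatorname{Re}s\leq-3\theta$.

If a matrix $L$ of size at most $m_0$ has its spectrum there, then
\[
\|e^{tL}\|\leq e^{-3\theta t}\sum_{i<m_0}\frac{(2t\|L\|)^i}{i!}.
\]
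To see this, put $L$ in triangular form by a unitary matrix and expand in the strictly triangular part. By Lemma~\ref{lem:block}, the norm of $e^{t\cA_0}$ on $E_\lambda/(E_\lambda\cap\cK)$ is therefore at most $C(1+\lambda)^{m_0}e^{-2\theta t}$. Since $\cK\subset E_0$, summing squares over $\lambda$ gives the estimate. \qed

\section{Global redshift effect}\label{sec:red}

We return to the full system \eqref{eq:wave}. The redshift enters through
\[
[\pt,e^{-t}D^\Sigma]=-e^{-t}D^\Sigma,\qquad[\pt,D^M]=0 .
\]
Commuting with $j$ unit derivatives along $\Sigma$ adds a positive bulk term, equal to $2j$ times the energy density, to the energy identity. We convert this term into the weight $e^{jt}$, which amounts to commuting with $D$. The next estimate is the precise form of \eqref{eq:introred}.

\begin{proposition}\label{prop:red}
There is $A\geq1$ with the following property. For each $N\geq n+q+2$ there are $c_N,C_N>0$ such that every smooth solution of \eqref{eq:wave} with $\|U\|_{C^1}\leq c_N$ on $[T,t]$ satisfies
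\[
\|U(t)\|_{H^N}\leq C_Ne^{A(t-T)}\Bigl(\|U(T)\|_{H^N}+e^{-T}+\sup_{[T,t]}\|U\|_{L^2}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $I,J$ be spatial indices and $U=(u,u_0,u_I)$. Then \eqref{eq:wave} gives
\begin{gather*}
\pt u=u_0,\qquad\pt u_I=\partial_Iu_0-(\pi_\Sigma)_I^Ju_J,\\
-g^{00}\pt u_0=2g^{0I}\partial_Iu_0+g^{IJ}\partial_Iu_J+(\text{terms without derivatives of }U).
\end{gather*}
We write this as $\pt U=\mathbf A^I(u)\partial_IU+\mathbf B(t,U)$. It is symmetrised by the positive form
\[
\langle\mathbf S(u)U',U'\rangle=|u'|^2-g^{00}|u'_0|^2+g^{IJ}\langle u'_I,u'_J\rangle .
\]
The coefficient $\mathbf A^I(0)$ is $D$-parallel. For small $U$, all derivatives of $\mathbf B$ are bounded uniformly in $t$. Since $\mathcal F(0)=0$, we have $\mathbf B(t,0)=O(e^{-t})$ in every norm.

The field $U_N=D^NU$ satisfies
\[
\pt U_N=\mathbf A^I(u)\partial_IU_N+\mathbf B'(t,0)U_N+G,
\]
where $\mathbf B'$ is the derivative in $U$. The error $G$ consists of:
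\begin{itemize}
\item terms in which a derivative falls on $\mathbf A^I(u)-\mathbf A^I(0)$;
\item $\mathbf A^I[D^N,\partial_I]U$ and $[D^N,\mathbf B'(t,0)]U$, which are of order $N-1$;
\item $D^N$ applied to $\mathbf B(t,0)$ and to the quadratic Taylor remainder of $\mathbf B$.
\end{itemize}
Moser's inequalities give
\[
\|G\|_{L^2}\leq C_N\bigl(\|U\|_{C^1}\|U\|_{H^N}+\|U\|_{H^{N-1}}+e^{-t}\bigr).
\]
The associated current satisfies
\begin{multline*}
\pt\langle\mathbf SU_N,U_N\rangle-\partial_I\langle\mathbf{SA}^IU_N,U_N\rangle\\
=\bigl\langle\bigl(\pt\mathbf S-\partial_I(\mathbf{SA}^I)+2\mathbf{SB}'(t,0)\bigr)U_N,U_N\bigr\rangle+2\langle\mathbf SG,U_N\rangle .
\end{multline*}
The matrices here do not act on the $N$ derivative indices, so their norms are independent of $N$. For $e_N^2=\int_X\langle\mathbf SU_N,U_N\rangle$ we obtain
\[
\pt e_N\leq A_0e_N+C_N\bigl(\|U\|_{C^1}e_N+\|U\|_{H^{N-1}}+e^{-t}\bigr),
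\]
with $A_0\geq0$ independent of $N$. Choose $c_N$ so that $C_Nc_N\leq1$, and use the interpolation inequality $C_N\|U\|_{H^{N-1}}\leq e_N+C_N'\|U\|_{L^2}$. Gronwall's lemma gives the claim with $A=A_0+2$.
\end{proof}

\section{Global existence}\label{sec:boot}

\subsection{Bootstrap argument}

\begin{proposition}\label{prop:late}
Assume (S1)--(S3), and let $m\geq2m_0+n+q+2$. There are $N,\varepsilon_0,C$, locally uniform in $f$, with the following property. Suppose that smooth initial data at $t=T$, prepared as in \eqref{eq:data}, have zero electric charge and
\[
\varepsilon:=\|U(T)\|_{H^N}+e^{-T}\leq\varepsilon_0 .
\]
Then the solution exists on $[T,\infty)\times X$. There is a symmetric tensor $z_+$ on $\Sigma$ with $\|z_+\|_{H^m}\leq C\varepsilon$ and
\begin{equation}\label{eq:conv}
\|\uu(t)-\uu_{z_+}\|_{H^m}\leq C\varepsilon e^{-\theta(t-T)} .
\end{equation}
\end{proposition}

\begin{proof}
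Fix $N\geq m(3+2A/\theta)$, which is possible because $A$ does not depend on $N$. Let $z(t,x)$ be the average over $M$ of the $\Sigma\Sigma$-block of the rescaled $h$, and put $Q\uu=\uu-\uu_z$. The linear operator $Q$ is bounded on all Sobolev spaces, and $\pt z$ is the average of a component of $Q\uu$.

Write $r=t-T$. For a large constant $K$, suppose that on $[T,T^*]$
\begin{equation}\label{eq:BA}
\|Q\uu\|_{L^2}\leq K\varepsilon e^{-3\theta r/2},\qquad\|U\|_{H^N}\leq K\varepsilon e^{Ar}.
\end{equation}
Below, $C$ is independent of $K,T,T^*$, and $\varepsilon_0$ is small depending on $K$.

\emph{Step 1: interpolation.} By the choice of $N$, \eqref{eq:BA} implies $\|Q\uu\|_{H^m}\leq CK\varepsilon e^{-\theta r}$. Put $z^*=z(T^*)$ and $w=\uu-\uu_{z^*}$. Integrating $\pt z$ gives
\begin{equation}\label{eq:mid}
\|\uu\|_{H^m}\leq CK\varepsilon,\qquad\|w\|_{H^m}\leq CK\varepsilon e^{-\theta r}.
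\end{equation}
In particular $z^*$ is uniformly small and $\|U\|_{C^1}\leq c_N$.

\emph{Step 2: decay on the fibres.} Since $\mathcal F(\uu_{z^*})=0$, Taylor's formula and \eqref{eq:fibre} give, on the fibre over $x$,
\[
\pt w=\cA_{z^*(x)}w+\mathcal E .
\]
As $H^m\subset C^{2m_0+2}$ and $2\theta\leq1$, we have
\[
\|\mathcal E\|_{H^{2m_0}(X)}\leq C\bigl(\|w\|_{H^m}^2+e^{-t}\bigr)\leq C\varepsilon e^{-2\theta r},
\]
provided $K^2\varepsilon_0\leq1$. Apply Duhamel's formula and Proposition~\ref{prop:lin} on each fibre, and take the $L^2$ norm in $x$. In the initial term we may replace $w(T)$ by $\uu(T)$, since their difference lies in $\cK$. Thus
\begin{equation}\label{eq:dist}
\bigl\|\dist_{L^2(M)}(w,\cK)\bigr\|_{L^2(\Sigma)}\leq C\varepsilon(1+r)e^{-2\theta r}.
\end{equation}

\emph{Step 3: the charge.} Let $\omega$ run through a basis of harmonic $(q-n-1)$-forms on $M$. Let $c_\omega$ be the $L^2(M)$ product of the rescaled $a$ with $\omega\wedge\mathrm{vol}_\sigma$. Then $\ell(w)=\bigl((\pt+n)c_\omega\bigr)_\omega$ is a bounded linear function of the state $w$ on a fibre. On $\cK$ it controls $Qw$, because it is injective on the states \eqref{eq:charged}. Hence for every state
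\[
\|Qw\|_{L^2(M)}\leq C\bigl(\dist_{L^2(M)}(w,\cK)+|\ell(w)|\bigr).
\]

By Lemma~\ref{lem:prop}, $*F$ is closed, so $\int_{\{t,x\}\times M}*F\wedge\omega=0$ for all $t,x$. Up to $O(e^{-t})$, this integral is a smooth function of $\uu|_M\in C^1(M)$ which vanishes at $\uu_{z^*}$. The variation of $*(f\Omega)$ with respect to the metric has at most one leg along $M$, and does not contribute. By \eqref{eq:ddelta}, the linearisation is therefore $\pm\det(1+z^*)^{-1/2}(\pt+n)c_\omega$. Consequently $|\ell(w)|\leq C(\|w\|_{H^m}^2+e^{-t})$.

Since $Qw=Q\uu$, we conclude from \eqref{eq:dist} that
\begin{equation}\label{eq:imp}
\|Q\uu\|_{L^2}\leq C\varepsilon e^{-3\theta r/2}.
\end{equation}

\emph{Step 4: top order.} Integrating $\pt z$ with \eqref{eq:imp} gives $\|\uu\|_{L^2}\leq C\varepsilon$. With \eqref{eq:mid},
\[
\|U\|_{L^2}\leq C\|\uu\|_{L^2}^{1/2}\|\uu\|_{H^2}^{1/2}\leq CK^{1/2}\varepsilon .
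\]
Proposition~\ref{prop:red} now gives $\|U\|_{H^N}\leq CK^{1/2}\varepsilon e^{Ar}$.

For $K$ large, this and \eqref{eq:imp} improve \eqref{eq:BA} by a factor of two. By continuity and the continuation criterion, the solution is global and \eqref{eq:BA} holds for all $t$. Step 1 then shows that $z(t)$ converges in $H^m$ to some $z_+$, and gives \eqref{eq:conv}.
\end{proof}

\subsection{Geodesic completeness}

\begin{lemma}\label{lem:complete}
The solution of Proposition~\ref{prop:late} is future causally geodesically complete.
\end{lemma}

\begin{proof}
The rescaled metric is uniformly close to $-dt^2+\sigma+\gamma$. So the rescaled components of a future causal vector $v$ are bounded by $C\,dt(v)$. As $X$ is compact, $t\to\infty$ along every future inextendible causal curve.

The rescaled Hessian of $t$ is a smooth function of $U$, and it equals $-(\sigma+z)$ when $u=(z,0)$ and $\partial u=0$. By \eqref{eq:conv}, $\nabla^2t(v,v)\leq Ce^{-\theta(t-T)}dt(v)^2$ for causal $v$. Along an affinely parametrised future causal geodesic we therefore have $\frac{d}{dt}\log\dot t\leq Ce^{-\theta(t-T)}$. So $\dot t$ is bounded, and the affine parameter tends to infinity.
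\end{proof}

\subsection{Applications}

We now prove the Theorem. Take $\Sigma=\Sp^n$ and $\sigma=\frac14g_{\Sp^n}$, and choose $m$ large in terms of $l$. Since $\cosh^2\!t\;g_{\Sp^n}=e^{2t}(1+e^{-2t})^2\sigma$, the data of \eqref{eq:FR} at time $T$ have $\varepsilon=O(e^{-T})$ by \eqref{eq:size}. Fix $T$ so that this is less than $\varepsilon_0/2$.

Next apply Cauchy stability on $[-T,T]$. For this purpose one can use \eqref{eq:red} after subtracting from $V$ its value for $(\bar g,0)$. If $\mathcal U$ is small, the perturbed solution exists on this interval, and its data at $t=\pm T$ are as close as we wish to those of \eqref{eq:FR}.

Scale these data by the factor $H$ determined by \eqref{eq:family}. They then have the magnetic flux of a solution \eqref{eq:FR}--\eqref{eq:par} with a nearby value of $f$. This solution also satisfies (S1)--(S3), and our constants are locally uniform in $f$. The Hodge decomposition provides small $F_1$ and $a_0$. So Proposition~\ref{prop:late} and Lemma~\ref{lem:complete} apply to the future of $t=T$ and, after reversing time, to the past of $t=-T$.

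By geometric uniqueness the three pieces embed in the maximal development. Their union is globally hyperbolic and causally geodesically complete, so it is the whole development. This proves (i).

Statement (ii), with $\sigma_+=\sigma+z_+$, follows from \eqref{eq:conv}. Higher time derivatives are estimated from \eqref{eq:fibre}, using $\mathcal F(\uu_{z_+})=0$. The errors and $z_+$ are $O(\varepsilon)$, and $\varepsilon$ can be made arbitrarily small by increasing $T$ and then shrinking $\mathcal U$. The Theorem is proved.

For Corollary~\ref{cor:hair}, take $M=\Sp^2$ and $f^2>n(n+1)/(n-1)$. There is no electric charge, so all data in $\mathcal U$ are admissible. By (ii), $|F|^2$ and the curvature converge to those of the limiting product. A product of two spaces of constant curvature and of dimension at least two is conformally flat only if the curvatures are opposite. So the limiting Weyl tensor is non-zero. \qed

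\appendix
\section{Instability at small flux}\label{app:inst}

\begin{proposition}
If $q\beta\leq\kappa$, there are smooth data arbitrarily close to those of \eqref{eq:FR}, with the same flux and charge, whose future development has one of the scalars $\log|F|^2$ and $|d\log|F|^2|_g^2$ unbounded.
\end{proposition}

\begin{proof}
Consider $g=-dt^2+e^{2\alpha(t)}g_{\Sp^n}+e^{2\psi(t)}\gamma$ and $F=f\Omega$, so that $|F|^2=f^2e^{-2q\psi}$. The $M$-components of \eqref{eq:E} and the Hamiltonian constraint are
\begin{gather*}
\ddot\psi+(n\dot\alpha+q\dot\psi)\dot\psi=\mathcal G(\psi):=\kappa(1-e^{-2\psi})-\beta(1-e^{-2q\psi}),\\
n(n-1)(\dot\alpha^2+e^{-2\alpha})+2nq\dot\alpha\dot\psi+q(q-1)\dot\psi^2=2\Lambda+f^2e^{-2q\psi}-q\kappa e^{-2\psi}.
\end{gather*}
Take $\psi(0)>0$ small and $\dot\psi(0)=\dot\alpha(0)=0$, and determine $\alpha(0)$ from the constraint. Since $q\beta\leq\kappa$, the function $\mathcal G$ is positive and increasing on $(0,\infty)$. Hence $\dot\psi\geq0$ for $t\geq0$.

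Suppose $(\psi,\dot\psi)$ stays bounded. The constraint then bounds $\dot\alpha$ and $e^{-\alpha}$, so the solution is future global and $\ddot\psi+C\dot\psi\geq\mathcal G(\psi(0))>0$. This forces $\psi\to\infty$, a contradiction.
\end{proof}

\section{Initial data}\label{app:data}

For $k_0=0$ and $E=0$ the constraints reduce to $dF_0=0$ and $R(g_0)=2\Lambda+|F_0|^2_{g_0}$. Put $g_0=e^{2\phi}\tilde g$. At the data of \eqref{eq:FR}, the linearisation in $\phi$ is $2(n+q-1)(\Delta_{\Sp^n\times M}-n)$. Since $\lambda_*>n$, its kernel consists of the first spherical harmonics on $\Sp^n$, which are odd under the antipodal map.

By the implicit function theorem, every antipodally invariant metric $\tilde g$ near $g_{\Sp^n}+\gamma$, together with any invariant closed form $F_0$ near $f\Omega$, yields initial data to which the Theorem applies. Their dependence on $M$ is unrestricted.

\end{document}
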